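\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bB}{\mathbf B}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\ko}{\widetilde{ko}}
\newcommand{\ku}{\widetilde{ku}}
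\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\bPos}{\overline{\mathrm{Pos}}}

\begin{document}

\title{Localised $\widehat A$-genera and the existence of invariant metrics of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Localised $\widehat A$-genera obstruct invariant metrics of positive scalar curvature. We prove a converse, which extends the classification theorems of Gromov--Lawson and Stolz to actions with fixed points. Let a group $G=\langle g\rangle$ of odd prime order act smoothly on a closed, simply connected manifold $M$ of dimension $n\geq5$, with fixed set of codimension at least four. Suppose that $n$ is odd, or larger than a constant depending only on $G$. If $M$ is not spin, then it has an invariant metric of positive scalar curvature. If $M$ is spin, then it has one exactly when $\alpha(M)$ and $\widehat A_g(M)$ vanish. The metric is obtained on $M$ itself, without passing to a multiple or to a product with Bott manifolds. We deduce a criterion for certain proper actions of infinite groups in terms of higher localised $\widehat A$-genera.
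\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask when the index-theoretic obstructions to an invariant metric of positive scalar curvature (PSC) are the only obstructions. Without a group action, the answer for closed, simply connected manifolds of dimension at least five is classical. A non-spin manifold always has a PSC metric, by Gromov--Lawson \cite{GL}. A spin manifold has one exactly when Hitchin's invariant $\alpha(M)\in KO_n$ vanishes, by Stolz \cite{Stolz92}.

An action with fixed points brings further obstructions. Guo and Mathai \cite{GM} attach to a proper, cocompact spin $\Gamma$-manifold its \emph{higher localised $\widehat A$-genera} $\widehat A_g(M,\omega)$. These are integrals over the fixed set of $g\in\Gamma$, weighted by classes from $\underline B\Gamma$. They conjecture that invariant PSC forces all of them to vanish, prove this in a range of cases, and point to a possible $KO$-theoretic version of the Gromov--Lawson--Rosenberg conjecture for proper actions. Our subject is the existence half of such a statement.

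Much is known about existence for free actions. The Gromov--Lawson--Rosenberg conjecture holds for finite groups with periodic cohomology \cite{KwS,BGS}, and Ma--Wang--Xie--Yu--Zhu \cite{MWXYZ} have recently given, for every fundamental group, a complete criterion after multiplication by Bott manifolds. Far less is known when there are fixed points. The basic case of $\Z/p$ acting on a simply connected manifold was taken up by Rosenberg--Weinberger \cite{RW} in 1988. Hanke \cite{Hanke} proved a general equivariant bordism principle, based on the surgery theorem of B\'erard Bergery \cite{BB}; his introduction also discusses low-dimensional results of Farsi. For circle actions with fixed points, Wiemeler \cite{W1,W2} obtained criteria that apply to a connected sum of $2^k$ copies of the manifold.

Let $p$ be an odd prime, let $G=\langle g\rangle$ have order $p$, and put $\zeta=e^{2\pi i/p}$. Let $\chi_a$ be the character $g\mapsto\zeta^{2a}$. The normal bundle of a fixed component $F$ of a $G$-manifold splits uniquely as $\bigoplus_{a=1}^{(p-1)/2}\nu_a\otimes\chi_a$, with each $\nu_a$ complex. If $M$ is closed and spin, its localised $\widehat A$-genus is
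\begin{equation}\label{eq Ahat}
\widehat A_g(M)=\sum_F\int_F\widehat A(F)\prod_{a}\prod_{x}\frac1{\zeta^ae^{x/2}-\zeta^{-a}e^{-x/2}},
\end{equation}
where $x$ runs over the Chern roots of $\nu_a$. Up to a sign convention, this is the value at $g$ of the equivariant Dirac index \cite{AS}. Hence it vanishes if $M$ has an invariant PSC metric. Our main result is:

\begin{theorem}\label{thm main}
For every odd prime $p$ there is an integer $n_0(p)$ with the following property. Let $M$ be a closed, simply connected manifold of dimension $n\geq5$, where $n$ is odd or $n\geq n_0(p)$. Let $G=\Z/p$ act smoothly on $M$, with all fixed components of codimension at least four.
\begin{enumerate}[(i)]
\item If $M$ is not spin, then it admits a $G$-invariant PSC metric.
\item If $M$ is spin, then it admits a $G$-invariant PSC metric if and only if $\alpha(M)=0$ and $\widehat A_g(M)=0$.
\end{enumerate}
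\end{theorem}

Since $\widehat A_g$ is zero in odd dimensions, we obtain:

\begin{corollary}
Let $M$ be a closed, simply connected manifold of odd dimension $n\geq5$ that admits a PSC metric. Then every smooth action on $M$ of odd prime order, with fixed set of codimension at least four, preserves some PSC metric.
\end{corollary}

Call a $G$-manifold \emph{admissible} if its fixed components have codimension at least four. We deduce Theorem \ref{thm main} from a statement about bordism classes.

\begin{theorem}\label{thm bordism}
Let $n$ be as in Theorem \ref{thm main}, and let $M$ be a closed admissible $G$-manifold of dimension $n$. Suppose either that $M$ is oriented, or that $M$ is spin with $\alpha(M)=0$ and $\widehat A_g(M)=0$. Then there is an admissible oriented, respectively spin, bordism from $M$ to a $G$-manifold with an invariant PSC metric.
\end{theorem}

The higher genera of \cite{GM} enter when the group is infinite.

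\begin{corollary}\label{cor proper}
Let $\pi$ be a right-angled Artin group, for example $\Z^k$, or the fundamental group of a closed orientable surface. Let $\Gamma=\pi\times G$ act properly and cocompactly on a simply connected spin manifold $X$, preserving the spin structure. Suppose that $X^g$ has codimension at least four, and that $n=\dim X\geq n_0(p)+\operatorname{cd}\pi$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ admits a $\Gamma$-invariant PSC metric;
\item the Dirac class of $X$ vanishes in $KO_n^\Gamma(\underline E\Gamma)$;
\item the Dirac class of $X/\pi$ vanishes in $KO_n(B\pi)$, and all the higher localised $\widehat A$-genera $\widehat A_g(X,\omega)$ vanish.
\end{enumerate}
\end{corollary}

\begin{remark}
For each $p$, Theorem \ref{thm main} leaves finitely many even dimensions undecided. We do not compute $n_0(p)$. Involutions, groups of composite order and fixed components of codimension two are not treated.
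\end{remark}

The proof has two main steps. The first is algebraic. In large degrees, we show that the fixed-point data annihilated by $\widehat A_g$ are generated by those of $\CP^3$-bundles, of $\HP^2$, and of the Fermat hypersurface of degree $p$ in $\CP^{p+1}$. That projective bundles impose addition laws on genera is a familiar idea from the theory of elliptic genera \cite{HBJ,KS}. The Fermat hypersurface supplies a further relation, which disposes of fixed components of small codimension.

This step realises the fixed-point data of $M$ by a PSC manifold \emph{with boundary}. The boundary bounds a free $G$-manifold, and the difficulty is to make it bound one with PSC. Bordism groups of PSC metrics are not known. In the second step we show that the part of them that concerns us is controlled by a symmetric $2$-cocycle, so that Lazard's lemma \cite{Lazard} applies.

Section \ref{sec prelim} collects definitions and the results we quote. The two steps are carried out in sections \ref{sec algebra} and \ref{sec secondary}. They are combined, one prime at a time, in section \ref{sec proofs}.

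\section{Preliminaries}\label{sec prelim}

\subsection{Notation}
We treat the spin and oriented cases together, and write $\Omega_*$ for either bordism theory. Actions preserve the given structure. Since $p$ is odd, an action of $G$ on a simply connected spin manifold lifts uniquely to the spin structure. We identify $\Omega_*(BG)$ with the bordism of free $G$-manifolds. The reduced groups $\tO_*(BG)$ are $p$-torsion, and are the same in the two cases. We write $S^1$ for the unit circle in $\chi_1$, and $h=(p-1)/2$. The letter $\ell$ denotes a prime.

\subsection{Known results}\label{subsec known}
We use the following.
\begin{enumerate}[(K1)]
\item Every class in $\Omega_n^{\SO}$ with $n>0$ has a PSC representative \cite{GL}. So does every class in $\Omega^{\Spin}_n$ with $n\geq5$ and $\alpha=0$ \cite{Stolz92}.
\item Every class in $\tO_n(BG)$ with $n\geq3$ has a PSC representative. For $n=3$ the group is generated by a lens space, and for $n=4$ it is zero. For $n\geq5$ this follows from the Gromov--Lawson--Rosenberg conjecture for $G$ \cite{KwS,BGS}, as $KO_n(\mathbb RG)$ has no $p$-torsion.
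\item Localised at $2$, the map $\Omega_n^{\Spin}(X)\to ko_n(X)$ is onto for every space $X$. Its kernel consists of the classes of $\HP^2$-bundles with structure group $\mathrm{PSp}(3)$ over spin manifolds mapping to $X$ \cite{Stolz94}.
\item $\Omega^{\Spin}_*[\frac12]=\Omega^{\SO}_*[\frac12]=\Z[\frac12][\delta,m_2,m_3,\dots]$, where $\delta$ has degree $4$ and $m_i$ is a spin $\HP^2$-bundle of dimension $4i$ with structure group $\mathrm{PSp}(3)$ \cite{KS}.
\item Let $W$ be a compact, connected, oriented admissible $G$-bordism from $N$ to $M$, with $\dim W\geq6$. Suppose that the inclusion of free parts $M_{\rm free}\subseteq W_{\rm free}$ is a $2$-equivalence. If $N$ has an invariant PSC metric, then so does $M$ \cite[Theorem A]{Hanke}.
\end{enumerate}
In (K4) we normalise $\widehat A(\delta)=\frac14$. Thus $\delta$ is a unit multiple of $[\CP^2]$. We write $\mathfrak m=(m_2,m_3,\dots)$.

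\subsection{Fixed-point data}
Let $\Phi_n$ be the bordism group of pairs $(F,\nu)$, where $F$ is closed, $\nu=\bigoplus_{a=1}^h\nu_a\otimes\chi_a$, and the disc bundle $D(\nu)$ has dimension $n$ and is spin, respectively oriented. Thus
$$\Phi_*=\tO_*(\bF),\qquad\bF=\bigvee_{k_1,\dots,k_h\geq0}MU(k_1)\wedge\dots\wedge MU(k_h).$$
This is a ring. Let $\bF^k$ and $\Phi^k$ be the parts in which $\nu$ has complex rank at least $k$.

A compact $G$-manifold $N$ with free boundary has fixed-point data $\varphi(N)\in\Phi$, which lie in $\Phi^2$ if $N$ is admissible. Taking the sphere bundle defines $\partial\colon\Phi_n\to\Omega_{n-1}(BG)$. By the Conner--Floyd sequence \cite{CF}, a class $\psi\in\Phi^1$ is the fixed-point data of a closed $G$-manifold exactly when $\partial\psi=0$. Moreover, two closed admissible $G$-manifolds with the same data differ, up to admissible bordism, by a free one.

\begin{definition}
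A compact admissible $G$-manifold with free boundary is \emph{positive} if it is equipped with an invariant PSC metric that is a product near the boundary. A class in $\Phi^2$ is \emph{negligible} if it equals $\varphi(N)$ for a closed positive $N$.
\end{definition}

Negligible classes form a subgroup, so negligibility may be tested after localising at each prime $\ell$.

Let $\Pos_{n-1}(G)$ be the bordism group of closed free $G$-manifolds with an invariant PSC metric, where the bordisms also carry such metrics. Let $\bPos_{n-1}$ be its quotient by the classes $[\partial N]$ with $N$ positive and $\varphi(N)=0$. Then
$$\theta(\varphi(N))=[\partial N]\in\bPos_{n-1}$$
is a well-defined homomorphism on the group of data of positive manifolds. Forgetting the metric sends $\theta(\varphi)$ to $\partial\varphi$. By gluing, $\theta(\varphi)=0$ if and only if $\varphi$ is negligible.

\subsection{Bundle classes}
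Let a compact Lie group $K$ act isometrically on a closed, connected PSC manifold $P$, and let $G\to K$ have central image. Given $(F,\nu)$ and a principal $K$-bundle over $F$, let $N$ be the associated $P$-bundle over $D(\nu)$. The group $G$ acts on both base and fibre. Shrinking the fibres gives an invariant PSC metric that is a product near the boundary.

In the spin case, $P$ will be spin and $K$ will preserve its spin structure, with one exception. For the bundle $\mathbb P(L_0\oplus\dots\oplus L_3)$, we take the spin structure of $D(\nu)$ to be twisted by the line bundle $L_0L_1L_2L_3$, which makes $N$ spin.

If $N$ is admissible, we call $\varphi(N)$ a \emph{bundle class with fibre $P$}. This happens if $P$ is admissible, or if $\nu$ has rank at least two, or if $\nu$ has rank at least one and $G$ acts non-trivially on $P$.

\begin{lemma}\label{lem away}
Bundle classes are negligible at every prime $\ell\neq p$.
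\end{lemma}
\begin{proof}
If $\nu=0$, then $N$ is closed. Otherwise $S(\nu)/G$ defines a class in the bordism of $BG\times BK$, twisted as above if necessary. Its transfer to the bordism of $BK$ is zero, since $S(\nu)$ bounds $D(\nu)$. The transfer is injective after inverting $p$. Hence, for some $k$, the union of $p^k$ copies of $D(\nu)$ can be closed up by a free $G$-manifold over which the principal bundle extends equivariantly. The $P$-bundle over the result is closed and positive, and has data $p^k\varphi(N)$.
\end{proof}

\section{Fixed-point data in connective $K$-theory}\label{sec algebra}

\subsection{The ring of fixed-point data}
Let $\beta$ be the Bott class. For a line bundle $L$, write $L=1+\beta x$. Then
$$\cR:=\ku_*(\bF)=\Z[\beta][\,y_{a,j}:1\leq a\leq h,\ j\geq0\,],\qquad\deg y_{a,j}=2j+2,$$
where $y_{a,j}$ is dual to $x^j$ times the Thom class of $MU(1)$. Let $I$ be the ideal generated by the $y_{a,j}$, so that $I^k=\ku_*(\bF^k)$. Put
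$$y_a[L]=\sum_{j\geq0}y_{a,j}x^j,\qquad y_{-a}[L]=-L^{-1}y_a[L^{-1}].$$
This defines $y_a[L]$ for every non-zero $a\in\Z/p$.

We write $c$ for the complexification $\ko_*\to\ku_*$, and also for its composite with the orientation of spin bordism. By the index theorem, in even degrees
\begin{equation}\label{eq class}
c(F,\nu)=\beta^{\dim F/2}\int_F\widehat A(F)\prod_a\prod_LL^{1/2}y_a[L],
\end{equation}
where $L$ runs over the exponentials of the Chern roots of $\nu_a$. Complex conjugation acts on $\cR$, fixing the image of $c$ and sending $\beta$ to $-\beta$.

At an odd prime, $\Phi$ is a polynomial ring over $\Omega_*$ on generators of rank one. There $c$ identifies $\Phi/\mathfrak m\Phi$ with the conjugation invariants of $\cR$, and $c(\delta)=\beta^2/4$. In the oriented case, the map $\Phi\to\widetilde H_*(\bF)=\cR/\beta$ is onto with kernel $\Omega_{>0}\Phi$, and it is given by \eqref{eq class} at $\beta=0$.

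Define ring homomorphisms $\rho\colon\cR\to\Q(\zeta)[\beta]$ and $\kappa\colon\cR\to\F_p[e^{-1}]$ by
$$\rho(\beta)=\beta,\quad\rho(y_a[L])=\frac{\beta}{\zeta^aL-\zeta^{-a}},\qquad\kappa(\beta)=0,\quad\kappa(y_a[L])=\frac1{ae+x}.$$
We also write $\rho$ and $\kappa$ for $\rho c$ and $\kappa c$. Comparing \eqref{eq Ahat} with \eqref{eq class} gives $\rho(\varphi(M))=\beta^{n/2}\widehat A_g(M)$. The map $\rho$ commutes with conjugation, where $\bar\zeta=\zeta^{-1}$.

The map $\kappa$ integrates the inverse of the equivariant Euler class of $\nu$, with $e=c_1(\chi_1)$. The localisation formula in mod $p$ Borel cohomology therefore says that, for $\psi\in\Phi_{2m}$,
\begin{equation}\label{eq residue}
\kappa(\psi)=\mu e^{-m}\quad\Longrightarrow\quad[\partial\psi]=\mu\,[S(\chi_1^{\oplus m})/G]\ \text{ in }H_{2m-1}(BG)=\F_p.
\end{equation}

\begin{lemma}\label{lem image}
Let $\varpi=\beta/(\zeta-\zeta^{-1})$.
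\begin{enumerate}[(i)]
\item $\rho(\cR_{2m})\subseteq\varpi^m\Z[\zeta]$, and $\varpi^{-m}\rho\equiv e^m\kappa$ modulo $1-\zeta$.
\item For large $m$, we have $\rho(I^2_{2m})=\varpi^m\Z[\zeta]$, and the images of isolated fixed points span $\varpi^m\Z[\zeta+\zeta^{-1}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\rho(y_{a,j})=(-\zeta^a)^j\beta^{j+1}(\zeta^a-\zeta^{-a})^{-j-1}$. The number $(\zeta^a-\zeta^{-a})/(\zeta-\zeta^{-1})$ is a real unit congruent to $a$, which gives (i). For (ii), note first that $\rho(y_{1,0}^{m-2i}y_{1,1}^i)=(-\zeta)^i\varpi^m$. Secondly, a point with normal representation $\chi_1^{\oplus(m-i)}\oplus\chi_2^{\oplus i}$ has image $(\zeta+\zeta^{-1})^{-i}\varpi^m$.
\end{proof}

\subsection{Three kinds of relations}\label{subsec relations}

\subsubsection*{Complex projective bundles}
Let $k\in(\Z/p)^4$ be non-constant. Write $L_i=1+\beta x_i$, and define
\begin{equation}\label{eq Sk}
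S_k=\sum_{i=0}^3L_i\prod_{j\neq i}\Gamma_{ji},\qquad
\Gamma_{ji}=\begin{cases}L_i^{-1}y_{k_j-k_i}[L_j/L_i]&\text{if }k_j\neq k_i,\\(x_j-x_i)^{-1}&\text{if }k_j=k_i.\end{cases}
\end{equation}
Note that $\Gamma_{ij}=-\Gamma_{ji}$. The terms with poles combine into divided differences, so $S_k\in\cR[[x_0,\dots,x_3]]$.

Apply \eqref{eq class} to the fixed set of $\mathbb P(\bigoplus L_i\otimes\chi_{k_i})$ over a closed base $B$. The fixed components are projective subbundles, and we integrate along their fibres by summing over the coordinate points. The result is
$$\beta^{\dim B/2}\int_B\widehat A(B)(L_0L_1L_2L_3)^{1/2}S_k.$$
The action on $\CP^3$ is admissible unless some value occurs three times in $k$. For $k=(a,a,a,0)$ and $x_0=x_1=x_3=0$, the coefficient of $x_2^j$ in $-S_k$ is
$$r_{a,j}=y_{a,j+2}+\beta y_{a,j+1}-y_{a,0}^2y_{a,j}.$$

\subsubsection*{Quaternionic projective spaces}
Let $G$ act on one homogeneous coordinate of $\HP^{j+1}$ through $\chi_a$, where $j\geq1$. This action is admissible. Its fixed-point data consist of an isolated point and the class
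$$w_{a,j}=(\HP^j,H\otimes\chi_a),$$
where $H$ is the tautological bundle, of complex rank two. The class $c(w_{a,1})$ is, up to sign, the coefficient of $x^2$ in $y_a[L]y_a[L^{-1}]$. Hence the data of $\HP^2$ have class $\pm q_a$, where
$$q_a=y_{a,0}^4-(\beta y_{a,0}y_{a,1}-y_{a,1}^2+2y_{a,0}y_{a,2}).$$
The relative sign is forced by $\widehat A_g(\HP^2)=0$.

\subsubsection*{The Fermat hypersurface}
Let $X_a=\{z_0^p+\dots+z_{p+1}^p=0\}\subseteq\CP^{p+1}$, with $G$ acting on $z_0$ through $\chi_a$. Its anticanonical bundle is $\cO(2)$, so it is spin and Fano. By existence and uniqueness in the Calabi conjecture \cite{Yau}, it has an invariant metric of positive Ricci curvature.

The fixed set is a hypersurface $F\subseteq\CP^p$ of degree $p$. Its normal bundle is $L\otimes\chi_a$, where $L=\cO(1)=K_F^{-1}$. Put $\xi_a=c(\varphi(X_a))$. Modulo the linear parts $y_{a,j+2}+\beta y_{a,j+1}$ of the $r_{a,j}$, we have
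\begin{equation}\label{eq linear}
y_a[L]\equiv y_{a,0}+y_{a,1}(1-L^{-1})/\beta.
\end{equation}
Now $\widehat A(F)L^{1/2}$ is the Todd class of $F$. Since $F$ is Fano of even complex dimension $p-1$, we have $\chi(\cO_F)=\chi(K_F)=1$. So \eqref{eq class} gives, modulo the same linear parts,
\begin{equation}\label{eq Fermat}
\xi_a\equiv\beta^{p-1}y_{a,0}.
\end{equation}

\begin{definition}
Let $J_0\subseteq\cR$ be the ideal generated by the $r_{a,j}$, the $q_a$, and the coefficients of the series $S_k$ for admissible $k$. Put
$$J_1=J_0\cap I^2,\qquad J=J_1+\sum_a\xi_aI.$$
\end{definition}

The linear parts of the $r_{a,j}$ are independent over $\Z[\beta]$, and the other generators of $J_0$ lie in $I^2$. Hence $J_1$ is generated by those other generators together with the sets $r_{a,j}I$.

We record the geometric meaning of $J$. For each of the fibres $\CP^3$, $\HP^2$ and $X_a$ above, the possible bases form a group $\tO_*(\bB\wedge\bF')$. Here $\bF'=\bF$ if the fibre is admissible, and $\bF'=\bF^1$ if not. For $\CP^3$, the space $\bB$ is the Thom space of $L_0L_1L_2L_3$ over $BT^4$. For the other two fibres we use only products, and $\bB=S^0$. Let
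$$\tau\colon\ku_*(\bB\wedge\bF')\to I^2$$
be the $\cR$-linear map given by pairing with $S_k$, or by multiplying by $\pm q_a$ or $\xi_a$. The computations above show:

\begin{lemma}\label{lem tau}
The bundle class over a spin base $b$ has image $\tau(cb)$ in $\cR$. The ideal $J$ is contained in the sum of the images of the maps $\tau$. The ideal $J_1$ is contained in the sum of those belonging to $\CP^3$ and $\HP^2$.
\end{lemma}

The classes $cb$ span over $\Q[\beta]$, so each $\tau$ commutes with conjugation. For the same reason $\rho\tau=0$, because $\widehat A_g$ vanishes on closed manifolds with invariant PSC. In particular, $\rho$ annihilates $J_0$ and $J$.

\subsection{The kernel of the localised $\widehat A$-genus}

\begin{proposition}\label{prop kernel}\hfill
\begin{enumerate}[(i)]
\item For every $s\geq2$, we have $I^2_n\subseteq I^s+J$ for all large $n$.
\item There exists $s\geq2$ such that $I^s\cap\ker\rho\subseteq J_1$.
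\end{enumerate}
Consequently $I^2_n\cap\ker\rho=J_n$ for all large $n$.
\end{proposition}
\begin{proof}
For (i), it suffices to show that $(I^k+J)/(I^{k+1}+J)$ vanishes in large degrees for each $k\geq2$. In this module we may use \eqref{eq linear}. So it is generated over $\Z[\beta]$ by the monomials of length $k$ in the $y_{a,0}$ and $y_{a,1}$.

By \eqref{eq Fermat}, a monomial containing some $y_{a,0}$ is killed by $\beta^{p-1}$. The relation $q_a$ becomes $y_{a,1}^2=-\beta y_{a,0}y_{a,1}$. Finally, let $a\neq b$, and write \eqref{eq linear} as $y_a[L]\equiv A_a+C_aL^{-1}$, where $\beta C_a=-y_{a,1}$. At $x_0=x_1=0$, the quadratic part of $S_{(0,0,a,b)}$ becomes
$$-\beta\frac{d}{dL_0}\Big|_{L_0=1}\Big(L_0^{-1}\Big(A_a+C_a\frac{L_0}{L_2}\Big)\Big(A_b+C_b\frac{L_0}{L_3}\Big)\Big)=\beta\Big(A_aA_b-\frac{C_aC_b}{L_2L_3}\Big).$$
The coefficient of $x_2$ gives $y_{a,1}y_{b,1}=0$. Thus the module is finitely generated and killed by $\beta^p$, which proves (i).

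For (ii), let $S=\cR/J_0$. The relations $r_{a,j}$ show that $S$ is generated by $\beta$, the $y_{a,0}$ and the $y_{a,1}$. Hence it is Noetherian. We claim that $\rho$ is injective on $S[y_{a,0}^{-1}]$ for each $a$.

In this ring put $f=y_{a,0}^{-1}$ and $u=-f^2y_{a,1}$. The relations $q_a$ and $r_{a,0}$ give $u^2-\beta fu-1=0$. So $u$ is a unit and $\beta=(u-u^{-1})/f$, and the ring is an algebra over $\Z[f^{\pm1},u^{\pm1}]$. Set $f_k=f(u^{k-1}+u^{k-3}+\dots+u^{1-k})$, so that $\beta f_k=u^k-u^{-k}$. We show by induction that
\begin{equation}\label{eq induction}
y_{ka}[L]\,(f_k+u^kx)=1\qquad(1\leq k\leq p-1).
\end{equation}
For $k=1$, the relations $r_{a,j}$ give $y_{a,j}=(-u)^jf^{-j-1}$, as required.

Assume \eqref{eq induction} for $k$. Put $(k_0,k_1,k_2,k_3)=(0,k,k,k+1)$, and use the admissible weights $(k_ia)$. Over $\Z[f^{\pm1},u^{\pm1}]$, define
$$Z_i=u^{2k_i}L_i,\qquad G_{ji}=u^{-k_i-k_j}(Z_j-Z_i)/\beta.$$
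The $G_{ji}$ are polynomials in the $x_i$. By the cases $1$ and $k$ of \eqref{eq induction}, we have $\Gamma_{ji}=G_{ji}^{-1}$ unless $\{i,j\}=\{0,3\}$. The expression \eqref{eq Sk} is affine in the remaining quantity $\Gamma_{30}$. It vanishes identically when $G_{30}^{-1}$ is substituted for $\Gamma_{30}$, because
$$\sum_iZ_i\prod_{j\neq i}(Z_j-Z_i)^{-1}=0.$$
The coefficient of $\Gamma_{30}$ is $L_0/(G_{10}G_{20})-L_3/(G_{13}G_{23})$, and
$$Z_0(Z_1-Z_3)(Z_2-Z_3)-Z_3(Z_1-Z_0)(Z_2-Z_0)=(Z_0-Z_3)(Z_1Z_2-Z_0Z_3).$$
Hence, up to a unit, the relation \eqref{eq Sk} reads
$$\frac{u^{k-1}L_1L_2-u^{1-k}L_0L_3}{\beta}\cdot(\Gamma_{30}G_{30}-1)=0.$$
The first factor is a polynomial in which $x_1$ has the invertible coefficient $u^{k-1}L_2$. The second factor does not involve $x_1$. So $\Gamma_{30}G_{30}=1$.

If $k<p-1$, this is \eqref{eq induction} for $k+1$. If $k=p-1$, then $\Gamma_{30}=(x_3-x_0)^{-1}$. Clearing this denominator first, we obtain $G_{30}=x_3-x_0$. At $x_0=0$ this says that $f_p=0$ and $u^p=1$. Therefore $S[y_{a,0}^{-1}]$ is a quotient of
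$$\Z[f^{\pm1},u]/(1+u+\dots+u^{p-1}).$$
On this ring $\rho$ is given by $u\mapsto\zeta^a$ and $f\mapsto(\zeta^a-\zeta^{-a})/\beta$, which is injective. The claim follows.

Let $K$ be the kernel of $\rho$ on $S$. By the claim, $K$ is killed by a power of each $y_{a,0}$. Since $y_{a,1}^2\in y_{a,0}S$, it is killed by a power of $I$. The Artin--Rees lemma gives $K\cap I^sS=0$ for some $s\geq2$. Thus $I^s\cap\ker\rho\subseteq J_0\cap I^2=J_1$.
\end{proof}

\section{PSC bordism of projective bundles}\label{sec secondary}

At the prime $p$, Lemma \ref{lem away} does not apply, and we must control the boundaries of the manifolds representing bundle classes. Throughout this section, groups are localised at $p$ and $n=2N+2$. Manifolds are spin unless stated otherwise.

\subsection{Boundaries of bundle classes}
A \emph{family} $\pi$ consists of a fibre $P=\CP^3$ or $\HP^2$, and a homomorphism from a torus $T^r$ to the standard maximal torus of $\mathrm U(4)$ or $\mathrm{Sp}(3)$. The family is \emph{universal} if this homomorphism is the identity. We tacitly pass to the squaring cover of $T^r$. This makes the action preserve the spin structure, and does not change $BT^r$ at $p$.

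Let $z_1,\dots,z_r$ be the Euler classes of the universal line bundles in oriented cobordism. Let $(b_\alpha)$ be the basis of $\Omega_*(BT^r)$ dual to the monomials $z^\alpha$. For $b\in\Omega_*(BT^r)$, let $t_\pi(b)$ be the PSC bordism class of the $P$-bundle over $b$ with small fibres. Let $\cC$ be the $\Omega_*$-module of PSC bordism classes spanned by all the $t_\pi(b)$. It is generated by the $t_\pi(b_\alpha)$ of the two universal families.

Forgetting the metric maps $\cC$ to $\mathfrak m$. This map is onto by (K4), since $\Omega_*(BT^3)\to\Omega_*(B\mathrm{PSp}(3))$ is onto at odd primes. Choose lifts $\widetilde m_i\in\cC$ of the $m_i$. We consider three subgroups of $\bPos_{n-1}$:
\begin{itemize}
\item $E$, spanned by the products $C\times\sigma$ with $C\in\cC$ and $\sigma\in\tO_*(BG)$;
\item $E_0$, spanned by those with $\deg\sigma\geq3$;
\item $E'$, spanned by those with $C=\widetilde m_i$ for some $i$.
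\end{itemize}

\begin{proposition}\label{prop secondary}
For large $N$, the map $E\to\Omega_{n-1}(BG)$ is injective. In the oriented case, the same holds for the subgroup generated by the image of $E$ and the products $\CP^2\times\sigma$.
\end{proposition}

We first isolate the formal part of the proof. It is a simple instance of the Baas--Sullivan method in this subject; compare \cite{Fuehring}.

\begin{lemma}\label{lem formal}
The conclusions of Proposition \ref{prop secondary} hold if $E=E'$. For $N\geq3$, this equality holds provided the $\F_p$-vector space $E/E_0$ has dimension at most one when $N$ is even, and is zero when $N$ is odd.
\end{lemma}
\begin{proof}
On a product of two PSC manifolds, the metrics obtained by shrinking either factor are isotopic. Hence $m_i\widetilde m_j=m_j\widetilde m_i$. These Koszul relations present $\mathfrak m$, so $m_i\mapsto\widetilde m_i$ extends to an $\Omega_*$-linear section $\iota\colon\mathfrak m\to\cC$. Thus $E'$ is the image of $\mathfrak m\otimes_{\Omega_*}\tO_*(BG)$.

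The module $\tO_*(BG)$ has a free resolution of length one, given by the $p$-series of the formal group law \cite{CF}. Its matrix is triangular with $p$ on the diagonal. So $\operatorname{Tor}_1(\Omega_*/\mathfrak m,\tO_*(BG))=0$, and $\mathfrak m\otimes\tO_*(BG)$ injects into $\tO_*(BG)$. Hence $E'$ does too. In the oriented case, the same argument applies to the ideal $([\CP^2],m_2,m_3,\dots)$. This proves the first assertion.

If $\deg\sigma\geq3$, then $\sigma$ has a PSC representative by (K2). For $C\in\cC$, the manifold underlying $C-\iota[C]$ is null-bordant. Shrinking $\sigma$ shows that $(C-\iota[C])\times\sigma=0$. Thus $E_0\subseteq E'$.

The quotient $E/E_0$ is spanned by $\cC_{2N}\times S^1$, so it is killed by $p$. Forgetting the metric maps $E$ to $\mathfrak m\cdot\tO_*(BG)\cong\mathfrak m\otimes\tO_*(BG)$. This induces a map $E/E_0\to\mathfrak m\otimes_{\Omega_*}H_1(BG)$. If $N$ is even, then $\widetilde m_{N/2}\times S^1$ has non-zero image. Under the stated bound it therefore spans $E/E_0$, and $E=E'$. If $N$ is odd, the bound gives $E=E_0\subseteq E'$.
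\end{proof}

Fix a linear functional $\lambda\colon E/E_0\to\F_p$. For a family $\pi$, put
$$\lambda_\pi(z)=\sum_{|\alpha|=N-\dim P/2}\lambda\big(t_\pi(b_\alpha)\times S^1\big)z^\alpha\in\F_p[z_1,\dots,z_r].$$
Since $\lambda$ kills $\Omega_{>0}\cC\times S^1$, pulling back a family along a homomorphism of tori makes the corresponding linear substitution in $\lambda_\pi$. The polynomials of the two universal families determine $\lambda$.

For $a\in(\Z/p)^r$, let $G$ act on $P$ through $(\chi_{a_1},\dots,\chi_{a_r})$. Let $R_{\pi,a,\alpha}\in\Phi$ be the fixed-point data of the $P$-bundle over $b_\alpha$, and put $R_{\pi,a}=\sum_\alpha R_{\pi,a,\alpha}z^\alpha$.

\begin{lemma}\label{lem boundary}
Let $\psi\in\Phi^1$, and suppose that $R_{\pi,a,\alpha}\psi$ is a bundle class of degree $n$. Then $\theta(R_{\pi,a,\alpha}\psi)\in E$, and its image under $\lambda$ is the coefficient of $e^{-1}z^\alpha$ in $\kappa(\psi)\lambda_\pi(z+ae)$. Also, $\theta$ maps $(\mathfrak m\Phi^2)_n$ into $E_0$.
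\end{lemma}
\begin{proof}
The quotient of the boundary by $G$ is a $P$-bundle over $b_\alpha\times\partial\psi$. Its classifying map is composed with the self-map of $BT^r\times BG$ that twists the $i$-th line bundle by $\chi_{a_i}$. Write the resulting class as $\sum_\gamma b_\gamma\times\sigma_\gamma$, with $\sigma_\gamma\in\tO_*(BG)$. Then
$$\theta(R_{\pi,a,\alpha}\psi)=\sum_\gamma t_\pi(b_\gamma)\times\sigma_\gamma.$$
Modulo $E_0$, only the $\sigma_\gamma$ of degree one contribute, and these can be computed in homology. There $\sigma_\gamma$ is the cap product of $[\partial\psi]$ with the coefficient of $z^\alpha$ in $(z+ae)^\gamma$. The formula follows from \eqref{eq residue}.

For the last assertion, $\theta(m_i\psi)=\widetilde m_i\times\partial\psi$, and $\deg\partial\psi\geq3$ when $\psi\in\Phi^2$.
\end{proof}

\subsection{Identities between families}
For $w\in\Z^r$, non-zero modulo $p$, let $L_w$ be the associated line bundle. Its Euler class has image $z_w=(L_w^{1/2}-L_w^{-1/2})/\beta$ in $K$-theory. Given $a$, set
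$$Y(w)=\begin{cases}L_w^{1/2}y_{w\cdot a}[L_w]&\text{if }w\cdot a\neq0,\\z_w^{-1}&\text{if }w\cdot a=0.\end{cases}$$
As in subsection \ref{subsec relations}, we integrate over fixed components by summing over the points fixed by the torus. Modulo $\mathfrak m$, the series $R_{\pi,a}$ of the universal families are then
\begin{equation}\label{eq universal}
\sum_{i=0}^3\prod_{j\neq i}Y(t_j-t_i),\qquad\sum_{i=0}^2\prod_{j\neq i}Y(t_j-t_i)Y(t_j+t_i),
\end{equation}
where the $t_i$ are the coordinate weights. The series of the other families are obtained by restriction.

We need these formulas in a form independent of $a$. Let $\cU$ be the polynomial ring over $\Z_{(p)}[\delta]$ on symbols $f_w$, $v_w$, $f''_w$, subject only to the rule that $f$ and $f''$ are odd in $w$ and $v$ is even. For each $a$, we specialise them to
\begin{equation}\label{eq specialise}
f_w=1/Y(w),\qquad v_w=Df_w,\qquad f''_w=D^2f_w,\qquad\text{where }D=\beta L_w\frac{d}{dL_w}.
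\end{equation}
Then \eqref{eq universal} defines elements $R_\pi\in\cU[f_w^{-1}]$ that specialise to $R_{\pi,a}$ modulo $\mathfrak m$.

We also use three families with repeated weights. Their series are found by letting weights coalesce in \eqref{eq universal}, using $(Dz_w)^2=1+\delta z_w^2$. Up to sign, the resulting elements $R_\pi$ are as follows.
\begin{align*}
\CP^3\text{ with weights }(0,0,-s,t):&\quad\big((f_sv_t-v_sf_t)f_{s+t}+f_t^2-f_s^2\big)\big/f_s^2f_t^2f_{s+t},\\
\CP^3\text{ with weights }(0,0,0,t):&\quad\big(2v_t^2-f_tf_t''-\delta f_t^2-2\big)\big/2f_t^3,\\
\HP^2\text{ with weights }(0,0,t):&\quad\big(v_t^2-f_tf_t''-1\big)\big/f_t^4.
\end{align*}
Here $s$ and $t$ are any weights that are linearly independent modulo $p$. From now on, only families of these five kinds occur.

Define $\kappa\colon\cU\to\F_p[z_1,\dots,z_r]$ by $\delta\mapsto0$, $f_w\mapsto w\cdot z$, $v_w\mapsto1$ and $f''_w\mapsto0$. Let $\cU_\kappa$ be the localisation at $\ker\kappa$. It contains every $R_\pi$.

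\begin{lemma}\label{lem syzygy}
Fix an identity $\sum_\pi g_\pi R_\pi=0$ in $\cU_\kappa$. If $N$ is large, then $\sum_\pi\kappa(g_\pi)\lambda_\pi=0$ for every $\lambda$.
\end{lemma}
\begin{proof}
Clearing denominators, we may assume that $g_\pi\in\cU$. We may also assume that the identity is homogeneous, where $f$, $v$, $f''$ and $\delta$ have degrees $-2$, $0$, $2$ and $4$. Then $\Theta=\sum\kappa(g_\pi)\lambda_\pi$ is homogeneous of degree $N+d'$, with $d'$ independent of $N$.

Let $a$ be the $i$-th basis vector, and specialise by \eqref{eq specialise}. Multiply by a product $\Pi$ of series $Y(w)$ with $w\cdot a\neq0$, chosen so that every $\Pi g_\pi$ lifts to a homogeneous series $g'_\pi\in\Phi^2[[z]]$. Then
$$\sum_\pi g'_\pi R_{\pi,a}\in\mathfrak m\Phi^2[[z]].$$
The coefficient of $z^\alpha$ has degree $2|\alpha|+2d$, with $d$ independent of $N$. If $|\alpha|\leq N+1-d$, multiply this coefficient by an isolated fixed point so as to reach degree $n$, and apply $\lambda\theta$. By Lemma \ref{lem boundary}, the coefficient of $z^\alpha$ vanishes in
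$$\sum_\pi\kappa(g'_\pi)\lambda_\pi(z+ae)=\kappa(\Pi)\,\Theta(z+ae).$$
This equality holds because $\kappa$ sends the specialisation of $f_w$ to $w\cdot(z+ae)$.

The series $\kappa(\Pi)$ is a unit in $\F_p[e^{\pm1}][[z]]$. Hence $\Theta$ vanishes to order greater than $N+1-d$ at the $i$-th basis vector. As $\Theta$ is homogeneous, its degree in $z_i$ is less than $d+d'$. Thus the degree of $\Theta$ in each variable is bounded independently of $N$. Since its total degree is $N+d'$, it is zero for large $N$.
\end{proof}

\subsection{A symmetric cocycle}

\begin{proof}[Proof of Proposition \ref{prop secondary}]
Take $r=4$. On the ideal $\mathfrak a\subseteq\cU_\kappa$ generated by the $R_\pi$, write
$$\Lambda\Big(\sum g_\pi R_\pi\Big)=\sum\kappa(g_\pi)\lambda_\pi\in\F_p(z_1,\dots,z_4).$$
We shall compare different expressions for the same element only finitely many times, and these comparisons do not depend on $N$. So Lemma \ref{lem syzygy} justifies the notation for large $N$. We identify a weight $w$ with the linear form $w\cdot z$. Put
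$$B_t=v_t^2-\delta f_t^2-1,\qquad A_{s,t}=f_{s+t}-f_sv_t-v_sf_t,\qquad A'_{s,t}=v_{s+t}-v_sv_t-\delta f_sf_t.$$

These elements lie in $\mathfrak a$. Indeed, $B_t$ is the difference of the last two numerators listed above. The first numerator equals
\begin{equation}\label{eq A}
(f_sv_t-v_sf_t)A_{s,t}+f_s^2B_t-f_t^2B_s,
\end{equation}
and $\kappa(f_sv_t-v_sf_t)=s-t\neq0$. Finally,
\begin{equation}\label{eq Aprime}
B_{s+t}-B_s-B_t-B_sB_t=(v_{s+t}+v_sv_t+\delta f_sf_t)A'_{s,t}-\delta(f_{s+t}+f_sv_t+v_sf_t)A_{s,t},
\end{equation}
where the coefficient of $A'_{s,t}$ has image $2$ under $\kappa$.

By naturality of the $\lambda_\pi$, there is a polynomial $b$ and a rational function $a$ such that $\Lambda(B_t)=b(t)$ and $\Lambda(A_{s,t})=a(s,t)$. They are homogeneous of degrees $N$ and $N+1$. By \eqref{eq A}, $(s-t)a(s,t)$ is a polynomial. By \eqref{eq Aprime},
$$2\Lambda(A'_{s,t})=b(s+t)-b(s)-b(t).$$
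Define
$$C_{s,t}=A_{s,t}+\tfrac12(f_sB_t+f_tB_s),\qquad\omega(s,t)=\Lambda(C_{s,t})=a(s,t)+\tfrac12\big(s\,b(t)+t\,b(s)\big).$$
Since $C_{s,t}=C_{t,s}=-C_{-s,-t}$, the function $\omega$ is symmetric and odd. The element
$$A_{s+t,w}+v_wA_{s,t}+f_wA'_{s,t}=f_{s+t+w}-f_sv_tv_w-v_sf_tv_w-v_sv_tf_w-\delta f_sf_tf_w$$
is symmetric in $s,t,w$. Its image under $\Lambda$ is
$$\omega(s+t,w)+\omega(s,t)-\tfrac12\big((s+t)b(w)+(t+w)b(s)+(w+s)b(t)\big).$$
It follows that
$$\omega(s+t,w)+\omega(s,t)=\omega(s,t+w)+\omega(t,w).$$
Only the second of these four terms could have a pole along $s=t$, so $\omega$ is a polynomial.

Lazard's lemma \cite{Lazard} states that the symmetric polynomial solutions of this equation over a field, homogeneous of a given degree at least two, form a one-dimensional space. If $N$ is odd, then $\omega$ is both odd and of even degree, so $\omega=0$. By Lemma \ref{lem formal}, it remains to show that the linear map $\lambda\mapsto\omega$ is injective.

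Let $\pi$ be a universal family. In \eqref{eq universal}, replace each $f_{t_j\pm t_i}$ by $f_{t_j}v_{t_i}\pm v_{t_j}f_{t_i}$. This changes $R_\pi$ by a combination of the $A_{t_j,\pm t_i}$. The new expression vanishes under the substitution $f_{t_i}=z_i$, $v_{t_i}=(1+\delta z_i^2)^{1/2}$, because it becomes the torus-equivariant $\widehat A$-genus of $P$. The kernel of this substitution is generated by the $B_{t_i}$. Hence, in $\cU_\kappa$,
$$R_\pi=\sum_{i<j,\,\pm}g^\pm_{ij}\,C_{t_j,\pm t_i}+\sum_ih_iB_{t_i}.$$
Apply $\partial/\partial v_{t_i}$ and then $\kappa$. The left-hand side does not involve $v_{t_i}$. On the right, $\kappa$ kills each $C$, each $B$ and each $\partial C/\partial v_{t_i}$, while $\kappa(\partial B_{t_i}/\partial v_{t_i})=2$. So $\kappa(h_i)=0$, and
$$\lambda_\pi=\sum\kappa(g_{ij}^\pm)\,\omega(t_j,\pm t_i).$$
If $\omega=0$, then $\lambda_\pi=0$ for both universal families, and so $\lambda=0$.
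\end{proof}

\section{Existence of invariant PSC metrics}\label{sec proofs}

The results of the introduction follow from the next proposition, which we prove one prime at a time.

\begin{proposition}\label{prop negligible}
Let $n$ be odd or sufficiently large, and let $\varphi\in\Phi_n^2$ satisfy $\partial\varphi=0$. In the spin case, assume also that $\rho(\varphi)=0$. Then $\varphi$ is negligible.
\end{proposition}

\subsection{Odd primes}
Localise at an odd prime $\ell$. The groups $\Phi_n$ vanish for odd $n$, so let $n=2m$ be large. Averaging over conjugation in Lemma \ref{lem tau} gives the following. A class in $\Phi^2$ whose image lies in $J$ is a sum of bundle classes and an element of $\mathfrak m\Phi^2$. If the image lies in $J_1$, then only the fibres $\CP^3$ and $\HP^2$ are needed.

\begin{lemma}\label{lem odd}
Let $\varphi\in\Phi_n^2$ satisfy $\rho(\varphi)=0$. If $\ell\neq p$, then $\varphi$ is negligible. If $\ell=p$, then $\theta(\varphi)$ is defined and lies in $E$.
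\end{lemma}
\begin{proof}
By Proposition \ref{prop kernel}, $c(\varphi)\in J$. Elements of $\mathfrak m\Phi^2$ are sums of bundle classes with fibres $m_i$, on which $G$ acts trivially. So the case $\ell\neq p$ follows from Lemma \ref{lem away}.

Let $\ell=p$, and let $s$ be as in Proposition \ref{prop kernel} (ii). Write
$$\varphi=\varphi_1+\sum_a\varphi(X_a)\psi_a,\qquad c(\varphi_1)\in J_1,\quad\psi_a\in\Phi^1_{n-2p}.$$
By Lemma \ref{lem boundary}, $\theta(\varphi_1)\in E$.

The module $\tO_*(BG)/\mathfrak m$ is generated over $\Z_{(p)}[\delta]$ by the spheres $\sigma_k=S(\chi_1^{\oplus k})$, with relations given by the $p$-series. Modulo $p$ and $\mathfrak m$, this series is
$$(L^{p/2}-L^{-p/2})/\beta\equiv\beta^{p-1}z^p=(4\delta)^hz^p.$$
So every $\delta^h\sigma_k$ is divisible by $p$. The module is a finite $p$-group in each degree, hence it is generated additively by the $\delta^i\sigma_k$ with $i<h$.

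For large $n$ we can therefore find $\psi'_a\in\Phi^s+\mathfrak m\Phi^1$ with $\partial\psi'_a=\partial\psi_a$. Then $\psi_a-\psi'_a=\varphi(Z_a)$ for a closed $G$-manifold $Z_a$, and $X_a\times Z_a$ is closed and positive. Thus
$$\varphi=\varphi_1+\varphi_2+(\text{a negligible class}),\qquad\varphi_2=\sum_a\varphi(X_a)\psi'_a.$$
Now $c(\varphi_2)\in I^s\cap\ker\rho\subseteq J_1$, so $\theta(\varphi_2)\in E$ as well.
\end{proof}

In the spin case, this proves Proposition \ref{prop negligible} at $\ell\neq p$. At $\ell=p$, the class $\theta(\varphi)\in E$ maps to $\partial\varphi=0$, so it vanishes by Proposition \ref{prop secondary}.

In the oriented case, $\rho(\varphi)$ lies in $\varpi^m\Z_{(\ell)}[\zeta+\zeta^{-1}]$, and $\rho(\delta)=\frac14(\zeta-\zeta^{-1})^2\varpi^2$. If $\ell\neq p$, then $(\zeta-\zeta^{-1})^2$ is a unit. If $\ell=p$, it generates the maximal ideal. That ideal contains $\varpi^{-m}\rho(\varphi)$, by \eqref{eq residue} and Lemma \ref{lem image} (i). In both cases, Lemma \ref{lem image} (ii) gives
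$$\varphi=\varphi'+[\CP^2]\varphi'',\qquad\varphi',\varphi''\in\Phi^2,\quad\rho(\varphi')=0.$$
For $\ell\neq p$, both terms are negligible by Lemmas \ref{lem odd} and \ref{lem away}. For $\ell=p$, we have $\theta(\varphi)=\theta(\varphi')+\CP^2\times\partial\varphi''$. This vanishes by Lemma \ref{lem odd} and the oriented part of Proposition \ref{prop secondary}.

\subsection{The prime two}
Localise at $2$.

\subsubsection*{The oriented case}
By (K1) and Lemma \ref{lem away}, every element of $\Omega_{>0}\Phi^2$ is negligible. So only the homology class of $\varphi$ matters, and we may take $n$ even and large. Lift this class to $\widetilde\varphi\in I^2_n$. By Lemma \ref{lem image}, $\rho(I_n^2)=\rho(\beta I^2_{n-2})$, so we may choose the lift in $\ker\rho$. It then lies in $J$. Oriented bordism maps onto the homology of $\bB\wedge\bF'$. Hence Lemma \ref{lem tau}, read at $\beta=0$, shows that the homology class of $\varphi$ is that of a sum of bundle classes. So $\varphi$ is negligible.

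\subsubsection*{The spin case}
By (K3) and Lemma \ref{lem away}, we may work in $\ko_*(\bF^2)$. Let $W$ be the $ko_*$-span of the non-constant monomials in the classes $w_{a,j}$. Let $\eta\in ko_1$ be the generator.

We claim that every element of odd degree lies in $\eta W$. The homology of $\bF$ is free and concentrated in even degrees. In odd total degree, the $E^3$-page of the Atiyah--Hirzebruch spectral sequence is therefore the homology of the dual Steenrod square $\mathrm{Sq}^2_*$, tensored with the groups $ko_{8k+1}$. On $\F_2[y_{a,j}]$, this operation is the derivation with $y_{a,2i+1}\mapsto y_{a,2i}\mapsto0$. Its homology is the polynomial ring on the $y_{a,2i+1}^2$. The mod $2$ homology class of $w_{a,j}$ is $y_{a,j}^2$, so the claim follows.

The spaces $\HP^{j+1}$ and Lemma \ref{lem away} show that each element of $W$ differs by a negligible class from a $ko_*$-combination of isolated fixed points. Such a combination is killed by $\eta$, because $\eta$ kills the bottom cell of $MU(1)=\CP^\infty$. Multiplication by $\eta$ preserves negligible classes. We draw two conclusions:
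\begin{itemize}
\item every class of odd degree is negligible, and hence so is every multiple of $\eta$;
\item every class of even degree can be changed by a negligible class so that it is killed by $\eta$.
\end{itemize}
So let $n=2m$ be large, with $\eta\varphi=0$ and $\rho(\varphi)=0$. We use the exact sequence
$$\ko_{n+1}\xrightarrow{\ \eta\ }\ko_{n+2}\xrightarrow{\ c\ }\ku_{n+2}\xrightarrow{\ d\ }\ko_n\xrightarrow{\ \eta\ }\ko_{n+1},\qquad cd(b)=(b-\bar b)/\beta.$$
Write $\varphi=d\widetilde\varphi$ with $\widetilde\varphi\in I^2_{n+2}$. Since $\rho(\varphi)=0$, the element $\rho(\widetilde\varphi)$ is invariant under conjugation. So it lies in $\varpi^{m+1}\Z_{(2)}[\zeta+\zeta^{-1}]$. By Lemma \ref{lem image} (ii), we can make it zero by subtracting from $\widetilde\varphi$ a class in the image of $c$. This does not change $d\widetilde\varphi$.

Now $\widetilde\varphi\in J$ by Proposition \ref{prop kernel}, so it is a sum of elements $\tau(b)$. By (K3), $db$ lifts to spin bordism. The bundle class over such a lift has complexification
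$$\tau(cd\,b)=\big(\tau(b)-\overline{\tau(b)}\big)/\beta=cd\,\tau(b).$$
So it differs from $d\tau(b)$ by a multiple of $\eta$. Hence $\varphi$ is negligible. This completes the proof of Proposition \ref{prop negligible}.\qed

\subsection{Proofs of the main results}
Choose $n_0(p)\geq5$ so that Proposition \ref{prop negligible} holds for all $n\geq n_0(p)$.

\begin{proof}[Proof of Theorem \ref{thm bordism}]
By Proposition \ref{prop negligible}, there is a closed positive $N$ with $\varphi(N)=\varphi(M)$. So $M$ is admissibly bordant to $N\sqcup Z$ with $Z$ free. Consider
$$[Z/G]\in\Omega_n(BG)=\Omega_n\oplus\tO_n(BG).$$
The second component has a PSC representative by (K2). In the oriented case, the first has one by (K1). In the spin case, $\alpha(Z)=\alpha(M)-\alpha(N)=0$. Since $KO_n$ has no $p$-torsion, we have $\alpha(Z)=p\,\alpha(Z/G)$, and therefore $\alpha(Z/G)=0$. So (K1) applies again.
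\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The conditions in (ii) are necessary by the Lichnerowicz formula \cite{Hitchin}. For existence, let $W$ be the bordism given by Theorem \ref{thm bordism}, oriented in case (i) and spin in case (ii). The fixed set of $M$ has codimension at least four. So $M_{\rm free}$ is simply connected, and $\pi_2(M_{\rm free})=\pi_2(M)$.

The manifold $W_{\rm free}/G$ has the homotopy type of a finite complex, and its dimension is at least six. By surgeries in its interior, we make $W_{\rm free}$ connected and simply connected. Further surgeries kill the kernel of $w_2\colon\pi_2(W_{\rm free})\to\Z/2$. In case (ii) this kills all of $\pi_2$. In case (i) it leaves $\Z/2$, onto which $\pi_2(M_{\rm free})$ maps because $M$ is not spin. Now (K5) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor proper}]
The quotient $M=X/\pi$ is a closed admissible spin $G$-manifold with an invariant map to $B\pi$. The space $B\pi$ is stably a finite wedge of spheres, of dimensions $d_i\leq\operatorname{cd}\pi$. Represent these spheres, and the base point, by framed manifolds $Z_i\to B\pi$.

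On spaces with trivial $G$-action, admissible spin bordism and $KO^G_*$ are homology theories. So $M$ is admissibly bordant over $B\pi$ to $\bigsqcup_iM_i\times Z_i$, and
$$KO_n^\Gamma(\underline E\Gamma)=KO_n^G(B\pi)=\bigoplus_iKO^G_{n-d_i}.$$
The components of the Dirac class are the equivariant indices of the $M_i$.

The equivariant index of $M_i$ vanishes exactly when $\alpha(M_i)=0$ and $\widehat A_g(M_i)=0$. Indeed, the values of the complex index at non-trivial elements of $G$ are Galois conjugate, and the complex index detects every summand of $KO^G_*$ except that of the trivial representation. The $\alpha(M_i)$ are the components of the class of $M$ in $KO_n(B\pi)$. The numbers $\widehat A_g(M_i)$ are the genera $\widehat A_g(X,\omega)$, for $\omega$ in the basis dual to the $[Z_i]$. Thus (ii) and (iii) are equivalent.

If they hold, then Theorem \ref{thm bordism} applies to every $M_i$. The surgery argument above, carried out over $B\pi\times BG$, then gives (i). Conversely, (i) forces the index in $KO_n(C^*_r\Gamma)$ to vanish. The group $\Gamma$ has the Haagerup property, so its real assembly map is injective \cite{HK,BK}. This gives (ii).
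\end{proof}

\subsection{Special cases}

\subsubsection{Isolated fixed points}
Let $M$ be as in Theorem \ref{thm main} (ii), with $n=2m$ and finitely many fixed points. Suppose their tangent representations are $\chi_{a_1(x)}\oplus\dots\oplus\chi_{a_m(x)}$, compatibly with the orientation. Then $M$ has an invariant PSC metric exactly when it has some PSC metric and
$$\sum_{x\in M^G}\ \prod_{j=1}^m\frac1{\sin(2\pi a_j(x)/p)}=0.$$

\subsubsection{Projective hypersurfaces}
A smooth hypersurface of degree $d$ in $\CP^{m+1}$, with $m\geq3$, is simply connected. It is not spin when $m-d$ is odd. If also $2m\geq n_0(p)$, then every automorphism of order $p$ that fixes no divisor pointwise preserves a Riemannian PSC metric, however large $d$ is.

\end{document}
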